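# The Optimal Exponent for Truthful-in-Expectation Submodular Auctions with Value Queries

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study combinatorial auctions with $m$ items and submodular bidders who are accessed by value queries. Since 2011, the best approximation ratio of an efficient truthful-in-expectation mechanism has been known only to lie between $m^{c}$, for a small constant $c>0$, and about $\sqrt m$. We show that it is

$$m^{(2-\sqrt2)/4\,\pm\,o(1)}=m^{0.1464\ldots}.$$

The mechanism thins each bidder's bundle at a random rate, chosen so that the delivered welfare is concave for every submodular valuation. The matching lower bound holds for all truthful-in-expectation mechanisms, even with subexponentially many queries.

## 1. Introduction

There are $n$ bidders and a set $M$ of $m\ge2$ items. Bidder $i$ has a private *valuation* $v_i:2^M\to\mathbb R_{\ge0}$ that is monotone and submodular, with $v_i(\emptyset)=0$. A mechanism makes *value queries*, each of which returns one number $v_i(S)$. It outputs disjoint bundles $S_1,\dots,S_n$ and payments. It has *ratio* $R$ if the expected welfare $\mathbb E\sum_i v_i(S_i)$ is always at least $\mathrm{OPT}/R$. It is *truthful in expectation* (TIE) if truthful reporting maximizes each bidder's expected value minus payment, whatever the others report.

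### Previous results

Without incentives, the optimal ratio is $e/(e-1)$ [18, 13]. With incentives, the following was known.

* **Upper bound.** Dobzinski, Nisan and Schapira [4] gave a deterministic truthful mechanism with ratio $O(\sqrt m)$. Qiu and Weinberg [15] improved this to $O(\sqrt{m/\log m})$. To our knowledge, no better TIE mechanism was known.
* **Universal truthfulness.** For distributions over deterministic truthful mechanisms, ratio $m^{1/2-\varepsilon}$ requires exponentially many value queries (Dobzinski [2]).
* **Lower bound for TIE.** Dughmi and Vondrák [8] ruled out ratio $m^{c}$ for some constant $c>0$. Dobzinski and Vondrák [5] proved a computational analogue.

The gap between $m^c$ and $m^{1/2}$ is recorded in [8, Figure 1]. Better ratios are known in other settings. Examples are $e/(e-1)$ for matroid rank sums with a stronger oracle [7], and $O(\log\log m)$ with demand queries [16].

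### New results

Put

$$\gamma=(\sqrt2-1)^2=0.1715\ldots,\qquad \alpha=\frac{\gamma}{1+\gamma}=\frac{2-\sqrt2}{4}=0.1464\ldots$$

**Theorem 1.** In each of the following models there is an exactly TIE value-query mechanism with ratio

$$\min\{n^\gamma,m^\alpha\}\cdot e^{O(\sqrt{\log m})}.$$

(a) Values are integers in $[0,2^b]$, with $b$ known. The mechanism runs in worst-case time $\mathrm{poly}(n,m,b)$.

(b) Values are arbitrary reals and only queries are counted. The mechanism makes $\mathrm{poly}(n,m)$ queries in expectation.

In both cases, truthful bidders have nonnegative expected utilities and nonnegative expected payments.

**Theorem 2.** For every $\delta>0$ there is $c_\delta>0$ with the following property. Let $2\le n\le m$ and $Q\ge1$. Every TIE mechanism that makes at most $Q$ value queries in expectation on each input has ratio at least

$$c_\delta\min\left\{n^{\gamma-\delta},\ \frac{m}{n\,\ln n\,\ln(mQ)}\right\}.$$

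This holds even if all values are integers in $[0,4m^5]$.

If $n\le m^{1/(1+\gamma)}$, then $m/n\ge n^\gamma$. For larger $n$ we can add bidders with zero valuations. Hence, for every $n\le\mathrm{poly}(m)$, the best ratio with polynomially many queries is

$$\min\{n^\gamma,m^\alpha\}\cdot m^{\pm o(1)}.$$

Ratio $m^{\alpha-\varepsilon}$ requires $\exp(m^{\Omega(\varepsilon)})$ queries. Together with [2], Theorem 1 also separates TIE from universal truthfulness by a polynomial factor for this problem.

### Ideas and credit

Our starting point is the cascade auction of Jiang, Gao and Cai [10]; see also the concurrent work of Liu et al. [11]. They discard selected ads at random, with calibrated probabilities, so that the welfare actually delivered becomes a function that can be optimized exactly. Exact optimization over a bid-independent range then gives truthfulness.

We design such a thinning for submodular valuations. The goal is a concave welfare function, as in the convex rounding of Dughmi, Roughgarden and Yan [7]. Their independent rounding is not concave for general submodular functions. We let one random variable shift the thinning rates of all of a bidder's items. An integration by parts in this variable controls all mixed second derivatives at once (Section 2).

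Value queries give only estimates of expected welfare, and for this reason the mechanism of [6] is only approximately truthful. Section 3 obtains exact truthfulness. Section 4 proves Theorem 2. It uses hidden partitions as in [13, 8], but replaces the repeated bisection of [8] by many small multiplicative perturbations.

We write $y_+=\max\{y,0\}$.

## 2. A thinning with concave welfare

Fix

$$k=\min\{n,\lceil m^{1/(1+\gamma)}\rceil\},\qquad K=\lceil\log_2m\rceil+20 .$$

### 2.1 One bidder

Let $c_0=1+\sqrt\pi/2$. Define a probability density $\varphi$ and two increasing functions $r,h$ on $\mathbb R$ by

$$\varphi(t)=\frac1{c_0}\begin{cases}e^{t}&t<0,\\ e^{-t^2}&t\ge0,\end{cases}\qquad r(y)=e^{\,y+y_+^2/2},\qquad h(y)=\frac{1-e^{-r(y)/k}}{K}.$$

The derivative $h'$ is positive, bounded and Lipschitz, and it is smooth away from $0$. For $t,y\neq0$,

$$\frac{\varphi'(t)}{\varphi(t)}\le1-2t_+,\qquad \frac{h''(y)}{h'(y)}\le\frac{r''(y)}{r'(y)}\le2+y_+. \tag{1}$$

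Let $F$ be the multilinear extension of a valuation $v$. That is, $F(y)$ is the expected value of a set that contains each item $j$ independently with probability $y_j$. Monotonicity and submodularity give $0\le\partial_jF\le v(M)$ and $\partial_j\partial_lF\le0$ for all $j,l$.

The map $X(z)=e^{z^2+5z}$ is an increasing bijection from $[0,\infty)$ to $[1,\infty)$. For $z\in[0,\infty)^m$ and $\xi\in[1,\infty)^m$, define

$$G(z)=\int\varphi(t)\,F\big(h(t+z_1),\dots,h(t+z_m)\big)\,dt,$$

$$H_v(\xi)=G\big(X^{-1}(\xi_1),\dots,X^{-1}(\xi_m)\big).$$

**Lemma 3.** For every valuation $v$, the function $H_v$ is concave and $0\le\partial_jH_v\le v(M)$.

*Proof.* Write $h_j=h(t+z_j)$. Let $F_j$ and $F_{jl}$ denote the partial derivatives of $F$ at $(h_1,\dots,h_m)$. By dominated convergence, $G$ is $C^2$ and $\partial_jG=\int\varphi h_j'F_j\,dt$. For $d\in\mathbb R^m$,

$$d^{\top}\nabla^2G\,d=\int\varphi\Big[\sum_jd_j^2h_j''F_j+\sum_{j,l}d_jd_lh_j'h_l'F_{jl}\Big]dt .$$

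Since $F_{jl}\le0$ and $d_jd_l\ge-(d_j^2+d_l^2)/2$, the double sum is at most

$$-\sum_jd_j^2h_j'\sum_lF_{jl}h_l'=-\sum_jd_j^2h_j'\,\frac{dF_j}{dt}.$$

Integrate this term by parts. There are no boundary terms, because $\varphi h_j'$ is Lipschitz and vanishes at $\pm\infty$, while $F_j$ is bounded. We obtain

$$d^{\top}\nabla^2G\,d\le\sum_jd_j^2\int\varphi h_j'F_j\Big(2\frac{h_j''}{h_j'}+\frac{\varphi'}{\varphi}\Big)dt\le\sum_jd_j^2\,(2z_j+5)\,\partial_jG .$$

The last step uses (1), $F_j\ge0$, and $(t+z_j)_+\le t_+ +z_j$.

By the chain rule, the second derivative of $H_v$ in the direction $(d_jX'(z_j))_j$ equals

$$d^{\top}\nabla^2G\,d-\sum_jd_j^2\,\frac{X''(z_j)}{X'(z_j)}\,\partial_jG .$$

This is nonpositive because $X''(z)/X'(z)\ge2z+5$ and $\partial_jG\ge0$. The bound on $\partial_jH_v$ follows from $\varphi\le1$, $\int h'\le1$ and $X'\ge1$. ∎

The next lemma bounds the supply that the thinning uses and the value that it delivers.

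**Lemma 4.**

(i) For $z\ge0$, we have $\int\varphi(t)\,Kh(t+z)\,dt\le3X(z)/k$.

(ii) If $\xi_j\ge k$ for all $j$ in a set $O$, then $H_v(\xi)\ge v(O)/R_k$, where $R_k=K\,k^{\gamma}e^{3\sqrt{\ln k}+14}$.

*Proof.* (i) We have $Kh\le r/k$. For $t<0$, use $r(t+z)\le e^{z+z^2/2}$. For $t\ge0$, use

$$e^{-t^2}r(t+z)=e^{z^2+2z+1/2}\,e^{-(t-1-z)^2/2}.$$

Together these give $\int\varphi(t)r(t+z)\,dt\le c_0^{-1}(1+\sqrt{2\pi e})\,e^{z^2+2z}\le3X(z)$.

(ii) For $j\in O$ we have $z_j=X^{-1}(\xi_j)\ge\sqrt{\ln k}-5/2$. Put $t_0=(\sqrt2-1)\sqrt{\ln k}+5/2$.

Suppose $t\ge t_0$. Then $t+z_j\ge\sqrt{2\ln k}$, so $r(t+z_j)\ge k$ and $h(t+z_j)\ge1/(2K)$. By monotonicity and submodularity, $F$ is then at least $v(O)/(2K)$. Finally,

$$\Pr[t\ge t_0]\ge\tfrac12e^{-(t_0+1)^2}\ge\tfrac12k^{-\gamma}e^{-3\sqrt{\ln k}-49/4}.\qquad∎$$

### 2.2 Many bidders

Let $D=n(m+1)$. A point $x=(a,q)\in[0,1]^D$ has a coordinate $a_i$ for each bidder and a coordinate $q_{ij}$ for each bidder–item pair. Define its *excess* and the feasible polytope by

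$$\mathrm{ex}(x)=\Big(\sum_ia_i-k\Big)_++\sum_j\Big(\sum_iq_{ij}-1\Big)_+,\qquad P=\{x:\mathrm{ex}(x)=0\}.$$

The excess is convex and $1$-Lipschitz in $\ell_1$.

When $\mathrm{ex}(x)\le1$, the procedure $\mathrm{Round}(x)$ is as follows. Steps 2 and 3 follow Dobzinski, Fu and Kleinberg [3].

1. Each bidder $i$ is independently *active* with probability $a_i$. An active bidder draws $t_i\sim\varphi$ and requests each item $j$ independently with probability $Kh(t_i+z_{ij})$, where $z_{ij}=X^{-1}(1+kq_{ij}/a_i)$. Let $A_i$ be the requested set, which is empty for an inactive bidder.
2. Let $\mathcal E$ be the event that no item has more than $K$ requests. If $\mathcal E$ fails, allocate nothing. Otherwise *retain* each bidder $i$ with probability $1/(2\Pr[\mathcal E\mid A_i])$.
3. Independently for each item, select at most one of its requesters, each with probability exactly $1/K$. The selected requester receives the item if it was retained.

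We check that Step 2 is well defined. By Lemma 4(i), the expected number of requests for item $j$ is at most $3\sum_ia_i/k+3\sum_iq_{ij}\le12$. Let $Z$ count the requests for $j$ by bidders other than $i$. It is a sum of independent indicators, so

$$\Pr[Z\ge K]\le2^{-K}\,\mathbb E\,2^Z\le2^{-K}e^{12}\le\frac1{4m}.$$

A union bound over items gives $\Pr[\mathcal E\mid A_i]\ge3/4$.

Given $A_i$, bidder $i$ is therefore retained with probability exactly $1/2$. It then keeps each requested item independently with probability $1/K$. When $\mathrm{ex}(x)>1$, we let $\mathrm{Round}(x)$ perform Step 1 and apply this same thinning to each bidder separately. The bundles may then overlap. They are used only for estimation and are never allocated.

For every $x$ in the cube, the expected total value of the bundles is

$$W(x)=\frac12\sum_ia_i\,H_{v_i}\big(\mathbf 1+kq_i/a_i\big),$$

where a term with $a_i=0$ is $0$. Let $V=\sum_iv_i(M)$.

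**Lemma 5.** The function $W$ is concave and $kV$-Lipschitz in $\ell_1$, with values in $[0,V]$. If $I$ is a set of at most $k$ bidders and the bundles $(O_i)_{i\in I}$ are disjoint, then

$$\max_PW\ge\frac1{2R_k}\sum_{i\in I}v_i(O_i).$$

*Proof.* Each term is the perspective of a concave function, so it is concave. It is continuous at $a_i=0$ because $0\le H_{v_i}\le v_i(M)$.

By Lemma 3, $0\le\partial W/\partial q_{ij}\le kV$. With $\xi=\mathbf 1+kq_i/a_i$,

$$2\,\partial W/\partial a_i=H_{v_i}(\xi)-\langle\nabla H_{v_i}(\xi),\xi-\mathbf 1\rangle .$$

By concavity and monotonicity, this lies between $H_{v_i}(\mathbf 1)\ge0$ and $H_{v_i}(\xi)\le V$. This proves the Lipschitz bound.

For the last claim, set $a_i=1$ and $q_{ij}=1$ for $i\in I$ and $j\in O_i$. Set all other coordinates to $0$, and apply Lemma 4(ii). ∎

$\mathrm{Round}$ does not use the valuations. For rational $x$ and $\zeta>0$, it can be simulated with fair bits in time polynomial in $1/\zeta$ and the length of $x$, so that the law of each bundle is within total variation $\zeta$ of the exact law. To do so, truncate and discretize the $t_i$, estimate $\Pr[\mathcal E\mid A_i]$ by sampling, and clip the estimate to $[3/4,1]$. The simulated bundles are still always disjoint when $\mathrm{ex}(x)\le1$.

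## 3. An exactly truthful mechanism

An allocation rule is *maximal in distributional range* (MIDR) if it exactly maximizes expected reported welfare over a bid-independent set of lotteries.

Any fixed mixture of MIDR rules becomes TIE with the following payments. Run the rule on $(0,v_{-i})$ and on $v$. Charge bidder $i$ the other bidders' welfare in the first run minus their welfare in the second. In expectation this is the VCG payment, so it lies between $0$ and bidder $i$'s expected reported value.

We define an ideal rule of this kind, simulate it with exponentially small error, and then remove the error.

### 3.1 The ideal rule

Choose integers $L,\beta\le\mathrm{poly}(n,m)$ with

$$\beta\ge16n(D\ln L+2),\qquad L\ge3\beta kD .$$

Define

$$\Gamma=\{0,\tfrac1L,\dots,\tfrac{L-1}L\}^D,\qquad \mathrm{pen}(x)=2k\,\mathrm{ex}(x),\qquad \Omega=\{x\in\Gamma:\mathrm{pen}(x)\le\tfrac1{8n}\}.$$

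On $\Omega$ the excess is at most $1$, so $\mathrm{Round}$ outputs disjoint bundles.

Let $\kappa$ be an accuracy parameter. Draw $N=\Theta(\beta^2(D\ln L+\kappa))$ independent random seeds for the simulation of $\mathrm{Round}$ with $\zeta=1/(2\beta)$. Suppose $V>0$, and put $w=W/V$. Let $\hat w(x)\in[0,1]$ be the total value of $\mathrm{Round}(x)$, averaged over the $N$ seeds and divided by $V$. This number can be computed exactly with polynomially many value queries.

Call the seeds *good* if $|\hat w-w|\le1/\beta$ on all of $\Gamma$. For each valuation profile, Hoeffding's inequality and a union bound show that the seeds are good with probability at least $1-2^{-\kappa-1}$.

For $\theta\in[0,\beta]$, define a distribution on $\Omega$ by

$$\mu_\theta(x)\propto\exp\big(\theta\hat w(x)-\beta\,\mathrm{pen}(x)\big).$$

The distribution $\mu_0$ does not depend on the bids. Every distribution $\mu$ on $\Omega$ has relative entropy

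$$0\le\mathrm{KL}(\mu\|\mu_0)\le\max_{x\in\Omega}\ln\frac1{\mu_0(x)}\le D\ln L+\frac\beta{8n}\le\frac\beta{4n}.$$

Therefore

$$\tau(\mu):=\frac1{2n}-\frac{\mathrm{KL}(\mu\|\mu_0)}\beta\in\Big[\frac1{4n},\frac1{2n}\Big].$$

Let $\mathcal L_\mu$ be the lottery that does each of the following with probability $1/2$.

* Draw $x\sim\mu$ and one of the $N$ seeds uniformly. Output $\mathrm{Round}(x)$ with that seed.
* Give all of $M$ to at most one bidder, choosing each bidder with probability $\tau(\mu)$.

For fixed seeds, these lotteries and the empty allocation form a bid-independent range. The expected welfare of $\mathcal L_\mu$ is $\frac V2\big(\mathbb E_\mu\hat w+\tau(\mu)\big)$. With $Z(\theta)=\mathbb E_{\mu_0}e^{\theta\hat w}$, we have the identity

$$\beta\,\mathbb E_\mu\hat w-\mathrm{KL}(\mu\|\mu_0)=\ln Z(\beta)-\mathrm{KL}(\mu\|\mu_\beta). \tag{2}$$

So $\mathcal L_{\mu_\beta}$ exactly maximizes welfare over the range, whether or not the seeds are good. If $V=0$, we choose the empty allocation.

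Huang and Kannan [9] used identity (2) to prove that the exponential mechanism is truthful. Here the entropy term is paid out as a chance of receiving $M$, so the scale of the values need not be known in advance.

The **ideal rule** $\mathcal I$ tosses a fair coin. On heads, it draws the seeds and runs $\mathcal L_{\mu_\beta}$. On tails, as in [4], it uses maximum-weight matching to find the best allocation that gives each bidder at most one item. This is a fixed mixture of MIDR rules.

**Lemma 6.** The rule $\mathcal I$ has ratio $\min\{n^\gamma,m^\alpha\}\,e^{O(\sqrt{\log m})}$.

*Proof.* Round a maximizer of $W$ over $P$ down to $\Gamma$. The resulting point lies in $P\cap\Gamma\subseteq\Omega$, and $w$ decreases by at most $kD/L\le1/\beta$. Compare $\mu_\beta$ with the point mass at this point. For good seeds, $\mathcal L_{\mu_\beta}$ has welfare at least

$$\frac V2\Big(\max_Pw-\frac2\beta+\frac1{4n}\Big)\ge\frac12\max_PW .$$

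Let $(O_i)$ be an optimal allocation, and let $I$ consist of the $k$ bidders with the most items. By Lemma 5, the first branch obtains $\Omega(1/R_k)\sum_{i\in I}v_i(O_i)$. Since $k\le m$, we have $R_k\le\min\{n^\gamma,m^\alpha\}e^{O(\sqrt{\log m})}$. If $k=n$, this finishes the proof.

Otherwise $n^\gamma\ge m^\alpha$, and each $i\notin I$ has $|O_i|\le m/k\le m^\alpha$. By subadditivity, the best single item of such a bundle is worth at least $m^{-\alpha}v_i(O_i)$. So the matching obtains at least $m^{-\alpha}\sum_{i\notin I}v_i(O_i)$. ∎

### 3.2 Simulation

We use two standard results.

* **Isoperimetry** [12]. Let $\nu$ be a log-concave probability measure on a convex body of diameter $\Delta$. Every measurable partition $U_1,U_2,U_3$ of the body satisfies
$$\nu(U_3)\ge\frac{2\,\mathrm{dist}(U_1,U_2)}{\Delta}\min\{\nu(U_1),\nu(U_2)\}.$$
* **Conductance** [17]. A lazy reversible Markov chain with stationary law $\pi$ and conductance $\phi$ is within total variation $2^{-\kappa}$ of $\pi$ after $O\big(\phi^{-2}(\kappa+\ln(1/\pi_{\min}))\big)$ steps.

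**Lemma 7.** There is an algorithm $\mathcal F$ that makes $\mathrm{poly}(n,m,\kappa)$ queries and always outputs a feasible allocation, whose law is within total variation $2^{-\kappa}$ of the law of $\mathcal I$. In model (a), it runs in time $\mathrm{poly}(n,m,b,\kappa)$.

*Proof.* Bad seeds contribute error at most $2^{-\kappa-1}$, so assume the seeds are good. We first sample $\mu_\theta$ for any $\theta\in[0,\beta]$ by a grid walk, following Applegate and Kannan [1].

*Mixing on the full grid.* Let $\pi\propto\exp(\theta\hat w-\beta\,\mathrm{pen})$ on all of $\Gamma$. The function $\psi=\theta w-\beta\,\mathrm{pen}$ is concave and $3\beta k$-Lipschitz in $\ell_1$ on the cube. On the cell $x+[0,1/L]^D$, it differs from $\theta\hat w(x)-\beta\,\mathrm{pen}(x)$ by at most $2$. So on this cell, the log-concave probability density proportional to $e^\psi$ is within a factor $e^4$ of $L^D\pi(x)$.

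Let $S\subseteq\Gamma$. Apply isoperimetry with $U_1$ the union of the cells of $S$ and $U_3$ a layer around it, and let the width of the layer tend to $0$. The density integrates to at most $e^4L\min\{\pi(x),\pi(y)\}$ over the face between adjacent cells $x$ and $y$. Hence

$$\sum_{\substack{x\in S,\ y\notin S\\ \text{adjacent}}}\min\{\pi(x),\pi(y)\}\ge\frac{2e^{-8}}{L\sqrt D}\min\{\pi(S),1-\pi(S)\}.$$

The lazy Metropolis walk for $\pi$ therefore has conductance at least an absolute constant times $L^{-1}D^{-3/2}$. Also $\ln(1/\pi_{\min})\le\mathrm{poly}(n,m)$. So polynomially many steps give exponentially small error.

*Restricting to $\Omega$.* Let $x\in\Gamma\setminus\Omega$. By lowering coordinates, we find $x'\in\Gamma\cap P$ with $\|x-x'\|_1=\mathrm{ex}(x)$. Then

$$\ln\frac{\pi(x)}{\pi(x')}\le2+\beta k\,\mathrm{ex}(x)-\beta\,\mathrm{pen}(x)\le2-\frac\beta{16n}\le-\ln|\Gamma|.$$

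Summing over $x$ gives $\pi(\Gamma\setminus\Omega)\le\pi(\Omega)$. Since $\mu_\theta$ is $\pi$ conditioned on $\Omega$, polynomially many rejection trials sample it with exponentially small error. If all trials fail, we return the point $0\in\Omega$.

*The probability $\tau(\mu_\beta)$.* By (2) and $(\ln Z)'(\theta)=\mathbb E_{\mu_\theta}\hat w$,

$$\tau(\mu_\beta)=\mathbb E\Big[\frac1{2n}-\hat w(x)+\hat w(x')\Big],$$

where $x\sim\mu_\beta$, $\theta$ is uniform on $[0,\beta]$, and $x'\sim\mu_\theta$. Average $\mathrm{poly}(n,\kappa)$ independent copies of this bounded variable, and clip the average to $[0,1/n]$. The mean lies in $[\frac1{4n},\frac1{2n}]$, so by Hoeffding's inequality clipping changes the expectation by an exponentially small amount. Use the clipped average in place of $\tau(\mu_\beta)$. The law of the output depends only on its expectation.

Finally, computing all probabilities and $\theta$ to polynomially many bits adds only exponentially small error. ∎

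### 3.3 Proof of Theorem 1

**(a)** Run $\mathcal F$ with the payments described at the start of this section, using $\mathcal F$ for both runs. As an exception, a bidder who reports $v_i(M)=0$ receives nothing and pays nothing.

Put $e_0=3n2^{b-\kappa}$. Outside the exception, every expected utility and expected payment is within $e_0$ of its value under $\mathcal I$. The exception gives utility $0$. This is at most the truthful utility under $\mathcal I$, with equality for the zero valuation. So a misreport gains at most $2e_0$.

Following Nissim, Smorodinsky and Tennenholtz [14], we remove this gain by mixing with a strictly truthful mechanism. With probability $1/2$, run the following instead.

1. Choose a bidder $i$, each with probability at least $1/(2n)$.
2. Choose a uniform set $S\subseteq M$ and a uniform price in $\{\frac12,\frac32,\dots,2^b-\frac12\}$.
3. Sell $S$ to $i$ at that price if the reported value of $S$ exceeds it.

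Misreporting never helps in this branch. Every misreport changes some integer $v_i(S)$, and so causes a loss of at least $1/2$ at some price. Its expected cost in this branch is at least $e_1=2^{-m-b}/(4n)$.

Take $\kappa$ to be a sufficiently large multiple of $m+b+\log n$, so that $2e_0<e_1$. The mixture is then exactly TIE.

Reporting zero gives utility $0$, so truthful expected utility is nonnegative. A nonzero report pays at least $e_1>e_0$ in expectation in the new branch, so expected payments are nonnegative. The welfare is at least half that of $\mathcal I$, minus $2^{-\kappa}\mathrm{OPT}$. Lemma 6 gives the ratio.

**(b)** Let $\eta=2^{-m}$, and choose $\kappa=O(m\log(n+1))$ with $2^{-\kappa}\le\eta(n+1)^{-m}$. Write $\mathcal I(v)$ and $\mathcal F(v)$ for the two output laws. Let $\mathcal U$ be the uniform law on all $(n+1)^m$ allocations.

With probability $1-\eta$, run $\mathcal F$. Otherwise query all $n2^m$ values, which determine both laws, and sample from

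$$\mathcal U+\frac{1-\eta}{\eta}\big(\mathcal I(v)-\mathcal F(v)\big).$$

This is a probability distribution by the choice of $\kappa$. The overall law is exactly $(1-\eta)\mathcal I(v)+\eta\,\mathcal U$, which is a fixed mixture of MIDR rules. The rare branch adds $n$ queries in expectation. The payments above and Lemma 6 complete the proof. ∎

## 4. The lower bound

Notation in this section is independent of Sections 2 and 3. Put $p=2-\sqrt2$, and fix $\delta\in(0,\gamma)$.

We build a chain of random valuations. The first treats all items alike, and the last strongly prefers about $m/n$ of the items. Each valuation is dominated, up to a small error, by one that value queries cannot distinguish from its predecessor. Truthfulness then prevents the bidder's utility from growing much along the chain.

### 4.1 Hiding one perturbation

**Lemma 8.** Let $\varepsilon>0$ be sufficiently small, and put

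$$\lambda=1+\Big(\frac p{2(1-p)}+\delta\Big)\varepsilon^2 .$$

There is a $C^1$ function $\Phi$ on the cone $\{(x,d):|d|<x\}$ with the following properties.

(i) $\Phi(x,d)\ge x^p$, with equality when $|d|\le\varepsilon^2x$.

(ii) $(x+\varepsilon d)^p\le\lambda\,\Phi(x,d)$.

(iii) The derivatives of $\Phi$ in the directions $(1,1)$ and $(1,-1)$ are nonnegative, and each is nonincreasing along both directions.

*Proof.* Choose $0<c<p(1-p)$ with $\frac{p^2}{2c}\le\frac p{2(1-p)}+\frac\delta2$. Then choose $a>0$ with

$$4a+c(1+3a)^2\le p(1-p).$$

Let $\varepsilon$ satisfy $\varepsilon^2\le a$ and $p\varepsilon\le\min\{ca^2/2,\ \delta/2\}$.

Let $g$ be the even $C^1$ function that equals $1$ on $[0,\varepsilon^2]$, has $g''=c$ on $(\varepsilon^2,\varepsilon^2+a)$, has $g''=-c$ on $(\varepsilon^2+a,\varepsilon^2+2a)$, and is constant afterwards. Then $g\ge1$ and $|g'|\le a$, and $g''$ vanishes outside $[-3a,3a]$. Set

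$$\Phi(x,d)=x^pg(y),\qquad y=d/x .$$

Property (i) is immediate.

For (ii), note that $(1+\varepsilon y)^p\le1+p\varepsilon|y|$. If $|y|\ge\varepsilon^2+a$, this is at most $1+ca^2/2\le g(y)$. Otherwise put $y_0=(|y|-\varepsilon^2)_+$, so that $g(y)=1+cy_0^2/2$. Then

$$1+p\varepsilon|y|\le1+p\varepsilon y_0+p\varepsilon^3\le g(y)+\frac{p^2\varepsilon^2}{2c}+p\varepsilon^3\le\lambda g(y).$$

For (iii), write $\partial_\sigma=\partial_x+\sigma\partial_d$ for $\sigma=\pm1$. Then

$$\partial_\sigma\Phi=x^{p-1}\big[pg+(\sigma-y)g'\big]\ge x^{p-1}(p-2a)\ge0 .$$

Except at finitely many values of $y$,

$$\partial_{\sigma'}\partial_\sigma\Phi=x^{p-2}\big[p(p-1)g+(p-1)(\sigma+\sigma'-2y)g'+(\sigma-y)(\sigma'-y)g''\big].$$

The bracket is at most $-p(1-p)+4a+c(1+3a)^2\le0$. Inside the cone, a line in direction $(1,\pm1)$ meets each exceptional value of $y$ at most once. Since $\partial_\sigma\Phi$ is continuous, (iii) follows. ∎

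### 4.2 The random valuations

Fix a sufficiently small $\varepsilon=\varepsilon(\delta)$, and put

$$s=\frac mn,\qquad T=\Big\lfloor\frac{(1-\varepsilon)\gamma\ln n}{\varepsilon^2}\Big\rfloor,\qquad B=\frac2{p\varepsilon^4}\ln\big(4m(Q+1)\big).$$

We may assume that $n$ is large in terms of $\delta$ and that $s\ge40B$. Otherwise the bound in Theorem 2 is at most $1$ for small enough $c_\delta$.

Define $\omega>0$ by $(\omega s)^p=s\,n^{-(\gamma-\delta)}$. Take independent uniform signs $\chi_{t,j}$ for $1\le t\le T$ and $j\in M$. Define item weights

$$w_0(j)=\omega,\qquad w_t(j)=\lambda^{-1/p}(1+\varepsilon\chi_{t,j})\,w_{t-1}(j),$$

and write $w_t(R)=\sum_{j\in R}w_t(j)$. Call item $j$ *heavy* if $(s\,w_T(j))^p\ge s$.

**Lemma 9.** Each item is heavy with probability at least $1/n$.

*Proof.* Let $Y=\sum_t\chi_{t,j}$ and $z=(2+\sqrt2)\varepsilon$. By the standard large-deviation estimate for the binomial distribution,

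$$\Pr[Y\ge zT]=\exp\big(-T\,(z^2/2+O(z^4)+o(1))\big)\qquad(T\to\infty).$$

Since $\gamma(2+\sqrt2)^2=2$, we have $Tz^2/2\le(1-\varepsilon)\ln n$. So this probability is at least $1/n$ for small $\varepsilon$ and large $n$.

Suppose $Y\ge zT$. Then

$$\sum_t\ln(1+\varepsilon\chi_{t,j})=\frac T2\ln(1-\varepsilon^2)+\frac Y2\ln\frac{1+\varepsilon}{1-\varepsilon}\ge T\varepsilon^2\Big(2+\sqrt2-\frac12-\varepsilon^2\Big).$$

Now use $\ln\lambda\le\lambda-1$ and the identity $p\big(2+\sqrt2-\frac12-\frac1{2(1-p)}\big)=1$. They give

$$p\ln\frac{w_T(j)}\omega\ge T\varepsilon^2(1-\delta-\varepsilon^2)\ge(\gamma-\delta)\ln n .$$

The last inequality holds for small $\varepsilon$ and large $n$ because $\gamma<1$. By the definition of $\omega$, item $j$ is heavy. ∎

Put $x_0=B^{1/p}$ and $d_t(R)=\sum_{j\in R}\chi_{t,j}w_{t-1}(j)$. Define

$$f_t(R)=\big(x_0+w_t(R)\big)^p-B,\qquad g_t(R)=\Phi\big(x_0+w_{t-1}(R),\,d_t(R)\big)-B .$$

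The function $f_t$ is a valuation, and

$$w_t(R)^p-B\le f_t(R)\le w_t(R)^p. \tag{3}$$

Adding an item to $R$ moves the argument of $\Phi$ by a positive multiple of $(1,\pm1)$. So $g_t$ is also a valuation, by Lemma 8(iii).

Next we cap all marginal values at $1$:

$$F_t(S)=\min_{R\subseteq S}\big(f_t(R)+|S\setminus R|\big),\qquad G_t(S)=\min_{R\subseteq S}\big(g_t(R)+|S\setminus R|\big).$$

These are valuations bounded by $|S|$. For monotonicity, intersect a minimizer for the larger set with the smaller set. For submodularity, take minimizers $R,R'$ for $S,S'$, and use $R\cup R'$ for $S\cup S'$ and $R\cap R'$ for $S\cap S'$.

**Lemma 10.** For $1\le t\le T$:

(i) $F_t\le G_t+B$ pointwise.

(ii) For every fixed set $S$ and fixed weights $w_{t-1}$,

$$\Pr_{\chi_t}\big[G_t(S)\ne F_{t-1}(S)\big]\le\frac1{2m(Q+1)}.$$

*Proof.* (i) By (3) and Lemma 8(ii), every $R$ satisfies

$$f_t(R)\le\frac{\big(w_{t-1}(R)+\varepsilon d_t(R)\big)^p}\lambda\le g_t(R)+B .$$

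(ii) Lemma 8(i) gives $G_t\ge F_{t-1}$. Fix a minimizer $R$ in the definition of $F_{t-1}(S)$; it does not depend on $\chi_t$. Put $x=x_0+w_{t-1}(R)$.

Removing an item $j$ from $R$ cannot improve the minimum. Hence

$$1\ge x^p-\big(x-w_{t-1}(j)\big)^p\ge p\,x^{p-1}w_{t-1}(j).$$

Since $x^p\ge B$, we get $w_{t-1}(j)\le x/(pB)$ for all $j\in R$. Therefore $\sum_{j\in R}w_{t-1}(j)^2\le x^2/(pB)$. Hoeffding's inequality gives

$$\Pr\big[|d_t(R)|>\varepsilon^2x\big]\le2e^{-p\varepsilon^4B/2}=\frac1{2m(Q+1)}.$$

Outside this event, $g_t(R)=f_{t-1}(R)$ by Lemma 8(i), and so $G_t(S)\le F_{t-1}(S)$. ∎

**The hard instance.** Each bidder independently draws its own signs and has valuation

$$v=F_T+2F_0 .$$

The function $F_0$ is deterministic and is the same for all bidders.

**Lemma 11.** $\mathbb E\,\mathrm{OPT}\ge m/4$.

*Proof.* Suppose all items of a set $O$ are heavy. By (3), every $R\subseteq O$ satisfies

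$$f_T(R)\ge s\,(|R|/s)^p-B\ge\min\{|R|,s\}-B.$$

Hence $F_T(O)\ge\min\{|O|,s\}-B$.

Give each item to a uniformly random bidder for whom it is heavy, if there is one. By Lemma 9 and symmetry, the size of each bundle $O_i$ is binomial with mean at least $(1-1/e)s$. It stochastically dominates a binomial variable $Y$ with mean $0.63s$. As $s\ge40$,

$$\mathbb E\min\{|O_i|,s\}\ge\mathbb EY-\sqrt{\mathrm{Var}\,Y}\ge s/2 .$$

The expected welfare is thus at least $n(s/2-B)\ge m/4$. ∎

### 4.3 Utility along the chain

To cover integer valuations later, we assume slightly less than TIE. Assume that the mechanism accepts all valuations with $v(M)\le3m$, and that a misreport gains at most $1/m$ in expectation.

Fix a bidder and the reports of the others. Let $A(f)$ be the bidder's random bundle when it reports $f$. Let $u(f)$ be its expected utility when $f$ is both its report and its true valuation. Then

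$$u(f)\ge u(f')+\mathbb E\big[(f-f')(A(f'))\big]-1/m. \tag{4}$$

In particular,

$$f'\le f+C\ \text{ pointwise}\quad\Longrightarrow\quad u(f')\le u(f)+C+1. \tag{5}$$

For a valuation $f\le2m$, put

$$J(f)=\frac1m\sum_{l=1}^m\mathbb E\,f\big(A(lf/m)\big).$$

Apply (4) in both directions to $lf/m$ and $(l-1)f/m$, and sum over $l$. This gives

$$J(f)-3\le u(f)-u(0)\le J(f)+1. \tag{6}$$

So utility differences are determined, up to a constant, by the allocation rule. We need no assumption on how payments are computed.

**Lemma 12.** $\mathbb E\,u(2F_T)\le u(2F_0)+8TB$, where the expectation is over the bidder's signs.

*Proof.* Fix $t$, $l$, the weights $w_{t-1}$, and the mechanism's coins. The run on the report $2lF_{t-1}/m$ does not depend on $\chi_t$.

Consider the sets on which this run queries the bidder, together with the bidder's output bundle. Suppose $G_t$ agrees with $F_{t-1}$ on all of them. Then the run on $2lG_t/m$ is identical, and the output has the same value under both functions.

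There are at most $Q+1$ such sets in expectation over the coins. By Lemma 10(ii) and a union bound, some disagreement occurs with probability at most $1/(2m)$. Since $0\le2G_t\le2m$, it follows that

$$\mathbb E\,J(2G_t)\le\mathbb E\,J(2F_{t-1})+1 .$$

Combine this with Lemma 10(i), (5) and (6):

$$\mathbb E\,u(2F_t)\le\mathbb E\,u(2G_t)+2B+1\le\mathbb E\,u(2F_{t-1})+2B+6 .$$

Sum over $t$ and use $B\ge1$. ∎

### 4.4 Proof of Theorem 2

Let $S=A(v)$, where $v=F_T+2F_0$. By (5) and (4),

$$u(2F_0)\le u(v)+1,\qquad u(v)+\mathbb E\big[F_T(S)-2F_0(S)\big]\le u(2F_T)+1 .$$

Average over the signs and add Lemma 12. The utilities cancel, which leaves

$$\mathbb E\,F_T(S)\le2\,\mathbb E\,F_0(S)+8TB+2 .$$

Hence $\mathbb E\,v(S)\le4\,\mathbb E\,F_0(S)+10TB$. This holds for every bidder and every choice of the other bidders' valuations.

By (3) and the concavity of $x^p$, every allocation satisfies

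$$\sum_iF_0(S_i)\le\sum_i(\omega|S_i|)^p\le n(\omega s)^p=m\,n^{-(\gamma-\delta)} .$$

So the mechanism's expected welfare on the hard instance is at most

$$4m\,n^{-(\gamma-\delta)}+10\,nTB .$$

We have $T=O_\delta(\ln n)$ and $B=O_\delta(\ln(mQ))$. Comparing with Lemma 11 gives the claimed ratio.

It remains to treat a TIE mechanism that accepts only integer values in $[0,4m^5]$. Given a valuation $v\le3m$, define

$$\bar v(S)=\lfloor m^4v(S)\rfloor+|S|\,(2m-|S|).$$

Rounding changes each second difference by less than $2$. The added term is increasing and has second differences equal to $-2$. So $\bar v$ is an integer valuation bounded by $4m^5$, and $|\bar v/m^4-v|\le m^{-2}$.

Run the mechanism on the valuations $\bar v_i$, and divide its payments by $m^4$. Each query to $\bar v_i$ costs one query to $v_i$. A misreport gains at most $2m^{-2}\le1/m$, so the argument above applies. After rescaling, the rounding changes the welfare of every allocation by at most $1$, which affects only $c_\delta$. ∎

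## 5. Remarks

The two theorems determine the exponent, but not the lower-order factor $m^{o(1)}$. Theorem 2 is unconditional and concerns value queries only. Theorem 1(a) applies to every succinct representation of integer valuations that can be evaluated in polynomial time. We do not prove a matching computational lower bound for such representations.

## References

1. D. Applegate, R. Kannan. Sampling and integration of near log-concave functions. STOC 1991.
2. S. Dobzinski. An impossibility result for truthful combinatorial auctions with submodular valuations. STOC 2011. arXiv:1011.1830.
3. S. Dobzinski, H. Fu, R. Kleinberg. Truthfulness via proxies. arXiv:1011.3232.
4. S. Dobzinski, N. Nisan, M. Schapira. Approximation algorithms for combinatorial auctions with complement-free bidders. STOC 2005.
5. S. Dobzinski, J. Vondrák. The computational complexity of truthfulness in combinatorial auctions. EC 2012. arXiv:1202.2789.
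6. S. Dughmi, T. Roughgarden, J. Vondrák, Q. Yan. An approximately truthful-in-expectation mechanism for combinatorial auctions using value queries. arXiv:1109.1053.
7. S. Dughmi, T. Roughgarden, Q. Yan. From convex optimization to randomized mechanisms: toward optimal combinatorial auctions. STOC 2011. arXiv:1103.0040.
8. S. Dughmi, J. Vondrák. Limitations of randomized mechanisms for combinatorial auctions. FOCS 2011. arXiv:1109.1055.
9. Z. Huang, S. Kannan. The exponential mechanism for social welfare: private, truthful, and nearly optimal. FOCS 2012.
10. T. Jiang, M. Gao, S. Cai. A truthful-in-expectation 2-approximation for pair-specific cascade auctions in AI-generated content. arXiv:2610.34236.
11. J. Liu, Z. Liang, Z. Zhang, L. He, F. Qian. Truthful by omission: click thinning for LLM-native advertising. arXiv:2610.30999.
12. L. Lovász, M. Simonovits. Random walks in a convex body and an improved volume algorithm. Random Structures & Algorithms 4, 1993.
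13. V. Mirrokni, M. Schapira, J. Vondrák. Tight information-theoretic lower bounds for welfare maximization in combinatorial auctions. EC 2008.
14. K. Nissim, R. Smorodinsky, M. Tennenholtz. Approximately optimal mechanism design via differential privacy. ITCS 2012.
15. F. Qiu, S. M. Weinberg. Settling the communication complexity of VCG-based mechanisms for all approximation guarantees. STOC 2024.
16. A. Rubinstein, S. Singla. Improved combinatorial auctions with and without samples. arXiv:2610.17517.
17. A. Sinclair, M. Jerrum. Approximate counting, uniform generation and rapidly mixing Markov chains. Information and Computation 82, 1989.
18. J. Vondrák. Optimal approximation for the submodular welfare problem in the value oracle model. STOC 2008.
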